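# An asymptotic formula for the number of Sudoku squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the number of $n^2\times n^2$ Sudoku squares up to a factor $1+o(1)$. It was previously known up to a factor $e^{o(n^4)}$. The main step is a proof that, once the boxes are filled, the row constraints and the column constraints are asymptotically independent. This confirms the Kilfoil–Silver–Pettersen estimate, with a relative error of $O(n^{-4})$.

## 1. Introduction and main results

Let $n\ge2$ and $N=n^2$, and cut an $N\times N$ array into $N$ boxes of size $n\times n$. A *Sudoku square* is a filling of the array by symbols from $[N]=\{1,\dots,N\}$ in which each row, column and box contains every symbol once. Let $\mathrm{Sud}(n)$ be the number of such squares. The only known values are $\mathrm{Sud}(2)=288$ and $\mathrm{Sud}(3)\approx6.671\cdot10^{21}$, see [FJ06].

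The growth of $\mathrm{Sud}(n)$ is studied in [HM07], [MM17], [Lu17], [Be18] and [Ke18]. The upper bounds of Luria [Lu17] and Berend [Be18] and the lower bound of Keevash [Ke18] give
$$\mathrm{Sud}(n)=(n^2/e^3)^{n^4}e^{o(n^4)}.$$
To our knowledge this is the best two-sided estimate available, cf. [EZ26]. We prove an asymptotic formula.

**(1.1) Theorem.** *As $n\to\infty$,*
$$\mathrm{Sud}(n)=(1+o(1))\,\frac{(n!)^{2n^3}\,\big((n^2)!\big)^{3n^2}}{\big((n^3)!\big)^{2n}}\,\exp\Big\{-n^2+\frac{3n}2-\frac16\Big\}.$$

For $n=3$ the formula gives about $7.7\cdot10^{21}$.

**(1.2) Bands, stacks and independence.** A row of $n$ boxes is a *band* and a column of $n$ boxes is a *stack*. Let $\mathrm{Band}(n)$ count the fillings of one band in which each box and each row contains every symbol once.

Fill all boxes independently by random bijections. The row constraints hold with probability $\mathrm{Band}(n)^n/(N!)^N$, and so do the column constraints. Treating these two events as independent gives an estimate for $\mathrm{Sud}(n)$. It is due to Kilfoil for $n=3$, see [FJ06], and is known in general as the Kilfoil–Silver–Pettersen formula. For $n=3$ it is off by only $0.2\%$. We show that it is asymptotically exact.

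**(1.3) Theorem.** *We have*
$$\mathrm{Sud}(n)=\big(1+O(n^{-4})\big)\frac{\mathrm{Band}(n)^{2n}}{(N!)^N}.$$

Because of the exponent $2n$, we need $\mathrm{Band}(n)$ with a relative error of $o(1/n)$.

**(1.4) Theorem.** *We have*
$$\mathrm{Band}(n)=\frac{(n!)^N(N!)^{2n}}{(n^3)!}\exp\Big\{-\frac n2+\frac34-\frac1{12n}+o\Big(\frac1n\Big)\Big\}.$$

Counting bands amounts to counting partitions of $K_{n,N}$ into $n$ semiregular factors. Such partitions are enumerated in other ranges in [HM22].

**(1.5) Related methods.** We write the band count as a Fourier integral for conditioned independent variables and evaluate it, with corrections to the Gaussian term, in growing dimension. This method was used for contingency tables in [CM10] and [BH12].

The invariance in Lemma 3.2 is a property of harmonic polynomials on slices, cf. [FM19]. The splitting by degree and the estimate for injective maps in Section 3.4 have counterparts in [E+23]. The expansion in Lemma 4.4 follows Roos [Ro15]. The fourth moment of the row–column operator in Lemma 8.2 appears in Nezami's study of Gaussian permanents [Ne21].

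## 2. Two representations and the plan of the proof

**(2.1) Boxes.** Let $X$ be the set of maps $a:[N]\to[n]$ that take every value $n$ times, with the uniform probability measure. A filling of a box is a pair $(a,b)\in X\times X$ for which $s\mapsto(a(s),b(s))$ is a bijection onto $[n]^2$. Put $\Gamma(a,b)=|X|/(n!)^n$ for such pairs and $\Gamma(a,b)=0$ otherwise. Thus $\Gamma$ is the density of a random filling.

Let $\nu$ be the uniform probability measure on the tuples $(a_1,\dots,a_n)\in X^n$ such that $j\mapsto a_j(s)$ is a permutation for every symbol $s$. Index bands by $I$, stacks by $J$ and boxes by $e=(I,J)$. Then
$$\mathrm{Sud}(n)=\frac{\mathrm{Band}(n)^{2n}}{(N!)^N}\,Z,\qquad Z=\mathbf E\prod_e\Gamma(a_e,b_e),\tag{2.1.1}$$
where the $2n$ tuples $(a_{IJ})_J$ and $(b_{IJ})_I$ are independent with law $\nu$.

**(2.2) Bands.** The measure $\nu$ is the law of $N$ independent uniform permutations of $[n]$, conditioned on exactly $n$ of them sending $j$ to $l$, for all $j,l$. If $p$ is the probability of this event, then
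$$\mathrm{Band}(n)=(n!)^{2N}p.\tag{2.2.1}$$

Let $V=L^2([n])$ with the uniform probability measure. For a uniform permutation $\pi$ of $[n]$ and a matrix $z$ with rows $z_j\in V$, put
$$\Lambda(g_1,\dots,g_n)=\mathbf E\prod_jg_j(\pi(j)),\qquad\Lambda_z(g_1,\dots,g_n)=\Lambda(z_1g_1,\dots,z_ng_n).$$
Let $\varphi(z)=\Lambda(z_1,\dots,z_n)=\operatorname{per}z/n!$. Let $\mathbb T$ be the torus of $n\times n$ matrices with entries of modulus 1, with Haar probability measure $dz$, and write $z^{-n}=\prod z_{jl}^{-n}$. For $f_j\in V^{\otimes N}=L^2([n]^N)$, Fourier inversion gives
$$p\,\mathbf E_\nu\prod_jf_j(a_j)=\int_{\mathbb T}\Lambda_z^{\otimes N}(f_1,\dots,f_n)\,z^{-n}\,dz.\tag{2.2.2}$$
The integrand is invariant under *scaling*, that is, under multiplying rows and columns of $z$ by non-zero numbers. We compare $p$ with
$$p_0=\frac{(N!)^{2n}}{(nN)!\,(n!)^N}=(2\pi n)^{-N/2}e^{O(n\ln n)}.$$

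**(2.3) Levels.** The symmetric group $\mathfrak S_N$ acts by permuting symbols. In a unitary representation of $\mathfrak S_N$, let $\Pi_\lambda$ be the projection onto the isotypic component of a partition $\lambda$. The components with $\lambda_1=N-k$ form *level* $k$. The representation theory that we use can be found in [FH91].

The kernel $\Gamma$ defines a symmetric operator on $L^2(X)$ that commutes with $\mathfrak S_N$. Let $\Gamma_k$ be its part of level $k$. The kernel of $\Gamma_0$ is the constant 1. For an array $\mathbf k=(k_e)$ of non-negative integers, put
$$Z_{\mathbf k}=\mathbf E\prod_e\Gamma_{k_e}(a_e,b_e),\qquad K=\sum_ek_e.$$
Then $Z=\sum_{\mathbf k}Z_{\mathbf k}$ and $Z_{\mathbf 0}=1$.

**(2.4) The plan of the proof.** In Section 3 we split $\Gamma_k$ into small pieces that depend on $k$ symbols on each side. Section 4 collects estimates for permanents. In Section 5 we evaluate the main part of the integral (2.2.2). In Section 6 we bound the rest and obtain a bound for the correlations under $\nu$ that is a product over symbols. Section 7 deduces that $|Z_{\mathbf k}|\le(CK/N^2)^{K/4}$. Section 8 treats $K$ of order $N^2$, and Section 9 adds up the terms.

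**(2.5) Notation.** The letters $C$ and $c$ stand for positive absolute constants, not always the same, and $n$ is large. We write $(m)_d=m!/(m-d)!$ and $\omega_d=(d/n)^{d/2}$, with $\omega_0=1$. For a matrix $w$, the sum of its entries is $\sum w$, and $\|w\|_F$ and $\|w\|_{op}$ are its Frobenius and operator norms. In Sections 4–6, products and powers of matrices are entrywise, except for products written with a transpose. A scalar added to a matrix is added to every entry.

## 3. The kernel of a box

For $S\subset[N]$, we regard $V^{\otimes S}$ as the space of functions on $[n]^N$ that depend only on the coordinates in $S$. A family $f_S\in V^{\otimes S}$, indexed by the $k$-subsets $S$, is *harmonic* if $\sum_Sf_S$ has level $k$. Our goal here is the following decomposition.

**(3.1) Theorem.** *We have $\Gamma_1=0$. For $k\ge2$ there are functions $\Gamma_{S,S'}(a,b)$ in $V^{\otimes S}\otimes V^{\otimes S'}$, indexed by pairs of $k$-subsets, such that*

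1. *their sum equals $\Gamma_k$ on $X\times X$;*
2. *they form a harmonic family in $S$ for fixed $S',b$, and in $S'$ for fixed $S,a$;*
3. *$\|\Gamma_{S,S'}\|\le C^k(k/N)^{k/4+|S\setminus S'|}$.*

Let $Q_S$ be the average over the permutations that fix $S$ pointwise. By the branching rule, $Q_S$ vanishes on level $k$ if $|S|<k$.

Harmonic families are useful because they can be centered in any way we like.

**(3.2) Lemma.** *Let $\ell$ be a linear functional on $V$ with $\ell(1)=1$, and let $\Delta g=g-\ell(g)$. Every harmonic family satisfies $\sum_Sf_S=\sum_S\Delta^{\otimes S}f_S$.*

*Proof.* The identity on $V^{\otimes N}$ is $\sum_R\Delta_R$, where $\Delta_R$ applies $\Delta$ to the coordinates in $R$ and $\ell$ to the others. The operator $\sum_{|R|=j}\Delta_R$ commutes with $\mathfrak S_N$ and has its range in levels at most $j$. So it kills $\sum f_S$ when $j<k$. If $|R|\ge k$, then $\Delta_Rf_S=0$ unless $R=S$, because $\Delta1=0$. ∎

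**(3.3) Lemma.** *On level $k$, the central operator $L=\sum_{|S|=k}Q_S$ satisfies $L\ge1$. Moreover, on level $k$,*
$$\|Q_SQ_{S'}\|\le\binom{N-k}{j}^{-1}\le C^k\Big(\frac kN\Big)^j\qquad\text{for } |S|=|S'|=k,\ |S\setminus S'|=j.$$

*Proof.* Let $\bar\lambda$ be $\lambda$ without its first row. In the irreducible representation $\lambda$ the rank of $Q_S$ is $\dim\bar\lambda$. Hence $L$ acts by $\binom Nk\dim\bar\lambda/\dim\lambda\ge1$.

Let $S=\{s_1,\dots,s_k\}$ and $S\setminus S'=\{s_1,\dots,s_j\}$. Take $v=Q_Sv$ of level $k$. For an injective $k$-tuple $t$, let $v(t)$ be the image of $v$ under a permutation sending each $s_i$ to $t_i$. Put $v(t)=0$ for all other tuples. The sum of $v(t)$ over any one coordinate vanishes, since $Q_R=0$ for $|R|=k-1$. Therefore
$$\sum_{t_1,\dots,t_j\notin S}v(t_1,\dots,t_j,s_{j+1},\dots,s_k)=(-1)^j\sum_{t_1,\dots,t_j\in S}v(t_1,\dots,t_j,s_{j+1},\dots,s_k).$$
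The right side has at most $j!$ non-zero terms. Every vector in the range of $Q_{S'}$ is one of the $(N-k)_j$ injective terms on the left, for a suitable $v$, and $Q_S$ maps it to their average. This gives the first inequality, and the second is elementary. ∎

**(3.4) Proof of Theorem 3.1.** A function on $X$ fixed by $Q_S$ depends only on $a|_S$. We regard it as an element of $V^{\otimes S}$, equal to zero on the maps $S\to[n]$ that do not extend to $X$. Since $(n)_d\ge(n/e)^d$, this increases its norm by a factor of at most $e^{k/2}$. If $f\in L^2(X)$ has level $k$, then the family $(Q_Sf)$ is harmonic, because the construction commutes with $\mathfrak S_N$.

We first bound the Hilbert–Schmidt norm of $\Gamma_k$. For real $f,f'$ of level $k$, put $f_S=Q_SL^{-1/2}f$ and $f'_S=Q_SL^{-1/2}f'$. Then $\sum\|f_S\|^2=\|f\|^2$ in $L^2(X)$, and likewise for $f'$. Lemma 3.2, with $\ell$ the mean, gives
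$$\langle f,\Gamma f'\rangle=\sum_S\big\langle\Delta^{\otimes S}f_S,\Gamma f'_S\big\rangle=\sum_S\mathbf E\big[\iota(a,b)\,\Delta^{\otimes S}f_S(a)\,f'_S(b)\big].$$
In the last expression the cells $(a(s),b(s))$, $s\in S$, are independent and uniform in $[n]^2$, and $\iota$ is the density of $k$ random distinct cells.

Decompose $\iota$ orthogonally according to the set of cells on which each term depends. Only the term $\iota^\circ$ that involves all $k$ cells contributes. Hence
$$\|\Gamma_k\|_{HS}^2\le C^k\binom Nk\|\iota^\circ\|^2,\qquad\|\iota^\circ\|^2=\sum_j(-1)^{k-j}\binom kj\frac{N^j}{(N)_j}=\mathbf E\Big(\frac N\gamma-1\Big)^k,$$
where $\gamma$ is a gamma variable of shape $N+1$. For $k=1$ this vanishes. For $k\le N/4$ we have $\mathbf E(\gamma-N)^{2k}\le(CkN)^k$ and $\mathbf E\gamma^{-2k}\le(2/N)^{2k}$, so $\|\iota^\circ\|^2\le(Ck/N)^{k/2}$. For larger $k$ the same bound follows from $\|\iota\|^2\le e^k$.

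Now let $\Gamma_{S,S'}$ be the kernel of $Q_SL^{-2}\Gamma_kQ_{S'}$. Parts (1) and (2) hold by construction. This operator equals $(Q_SQ_{S'})(Q_{S'}L^{-2}\Gamma_k)$, and
$$\binom Nk\|Q_{S'}L^{-2}\Gamma_k\|_{HS}^2=\operatorname{tr}L^{-3}\Gamma_k^2\le\|\Gamma_k\|^2_{HS}.$$
Part (3) follows from Lemma 3.3. ∎

## 4. Permanents as multilinear forms

The number $N$ plays no role in this section, and the results apply to matrices of any large order $n$.

**(4.1) A norm.** For an $n$-linear form $T$ on finite-dimensional Hilbert spaces $H_1,\dots,H_n$, let $\|T\|$ be its largest modulus on unit vectors. Put
$$\|T\|_*=\sup\|T\otimes T'\|.$$
The supremum is over all $n$-linear forms $T'$ with $\|T'\|\le1$ on arbitrary spaces $H_j'$, and $T\otimes T'$ is an $n$-linear form on the spaces $H_j\otimes H'_j$.

This norm dominates $\|T\|$ and is submultiplicative under tensor products. Composing one argument with an operator multiplies it by at most the norm of that operator. A form with fewer arguments is treated as $n$-linear by taking $H_j=\mathbb C$ for the missing ones.

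**(4.2) Lemma.** *Let $T_I$ be forms on $(H_{IJ})_J$, let $T'_J$ be forms on $(H'_{IJ})_I$ and let $g_{IJ}\in H_{IJ}\otimes H'_{IJ}$. The value of $\bigotimes_IT_I\otimes\bigotimes_JT'_J$ on $\bigotimes g_{IJ}$ has modulus at most $\prod\|T_I\|_*\prod\|T'_J\|_*\prod\|g_{IJ}\|$.*

*Proof.* Applying $T_I$ to $\bigotimes_Jg_{IJ}$ leaves a vector $F_I\in\bigotimes_JH'_{IJ}$. Pairing with a unit vector of this space is a form of norm at most 1, so $\|F_I\|\le\|T_I\|_*\prod_J\|g_{IJ}\|$. It remains to evaluate $\bigotimes_JT'_J$ on $(F_1,\dots,F_n)$. ∎

We use the following inequality from [B+11, Section 4], which extends one of [C+06]. If $[n]$ is partitioned into blocks and $F_i\ge0$ depends only on the restriction of $\pi$ to the $i$-th block, then
$$\mathbf E\prod_iF_i\le\prod_i(\mathbf EF_i^2)^{1/2}.\tag{4.2.1}$$

**(4.3) Lemma.** *Fix some arguments of $\Lambda$ and leave the others free. Partition the arguments into blocks of the following kinds.*

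1. *One argument. Its cost is $1$ if it is free, and $\|y\|$ if it is fixed and equal to $y$.*
2. *Two fixed arguments $y,y'$. The squared cost is at most $\frac n{2(n-1)}(\|y\|^2\|y'\|^2+|\langle y,y'\rangle|^2)$. It is at most $\frac12(1+|\langle y,y'\rangle|^2)$ if $|y|=|y'|=1$ pointwise.*
3. *One free argument, restricted to functions of mean zero, and $m\ge1$ fixed arguments with $|y_i|=1$ pointwise and $\|y_i-1\|^2\le\beta$. The squared cost is $C(1/m+\beta)$.*

*The norm $\|\cdot\|_*$ of the resulting form is at most the product of the costs.*

*Proof.* Tensoring with $T'$ makes the free arguments Hilbert-space valued. We may average the integrand over permutations of the positions within each block. A block has at most one free argument, which absorbs the scalar factors of that block. By (4.2.1) it suffices to bound the $L^2$ norm of each averaged block. For the first two kinds this is a direct computation.

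For the third kind, let $l_0,\dots,l_m$ be the values of $\pi$ on the block, with $l_0$ belonging to the free argument $g$. Average over the transpositions $(0\,i)$. Up to a factor of modulus 1, we get
$$\frac1m\sum_{i=1}^mg(l_i)\,y_i(l_0)\overline{y_i(l_i)}.$$
The vector $\frac1m\sum g(l_i)$ has mean square at most $\|g\|^2/m$. The remainder has norm at most $\frac1m\sum\|g(l_i)\|\epsilon_i$, where $\epsilon_i=|y_i(l_0)-y_i(l_i)|\le2$. Its mean square is at most
$$\frac4m\|g\|^2+\max_{i\ne i'}\mathbf E\|g(l_i)\|^2\epsilon_{i'}^2\le C\Big(\frac1m+\beta\Big)\|g\|^2.\qquad∎$$

In particular, let $\Lambda_d$ be the form with $d$ free arguments of mean zero and all other arguments equal to 1. Using blocks of the third kind if $d\le n/2$, and of the first kind otherwise, we get
$$\|\Lambda_d\|_*\le C^d\omega_d.\tag{4.3.1}$$

**(4.4) Lemma.** *Let $B$ have zero row and column sums. The part $t_d$ of degree $d$ in $B$ of $\varphi(1+B)$ satisfies $t_1=0$ and $|t_d|\le(C\|B\|_F/n)^d$.*

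*Proof.* Regard $\Lambda_d$ as a linear functional on the $d$-th symmetric power of the space of functions of mean zero. Then $t_d$ is its value on the coefficient of $x^d$ in
$$\prod_j(1+xB_j)=\prod_j(1+xB_j)e^{-xB_j},$$
where we used $\sum_jB_j=0$. Taking absolute values of the coefficients of $(1+u)e^{-u}$ gives $2-(1-u)e^u\le e^{u^2}$ for $u\ge0$. So $|t_d|\le C^d\omega_d\,x^{-d}\exp\{x^2\|B\|_F^2/n\}$ for every $x>0$. Now optimize $x$. ∎

Let $P$ be the orthogonal projection onto the matrices of the form $(\xi_j+\eta_l)$. Fix a small absolute constant $\epsilon>0$. For a constant $A$, let
$$\Omega=\big\{w\in\mathbb C^{n\times n}:\ |w_{jl}|<5,\quad\|w\|_F^2<An,\quad\|Pw\|_F<\epsilon\sqrt n\big\}.$$

**(4.5) Lemma.** *For $n$ large in terms of $A$ and $w\in\Omega$, there are vectors $\xi,\eta$ with $\sum\xi_j=\sum\eta_l$ such that*
$$(1+\xi_j)(1+\eta_l)(1+w_{jl})=1+B_{jl},$$
*where $B$ has zero row and column sums. Moreover, $|\xi|,|\eta|\le2\|Pw\|_F/\sqrt n$, $\|B\|_F\le C\|w\|_F$ and*
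$$\varphi(1+w)=\exp\Big\{\frac1n\sum w+O\Big(\frac{\|Pw\|_F^2+A}n\Big)\Big\}.$$

*Proof.* Put $Y=(\xi_j+\eta_l)$, so that $\|Y\|_F^2\ge n(|\xi|^2+|\eta|^2)$. We need
$$B=w+Y+E,\qquad E=Yw+(\xi\eta^T)(1+w),\qquad Y=-Pw-PE.\tag{4.5.1}$$
The row and column means of $w$ have modulus at most $\epsilon$. Computing the row and column means of $Yw$ gives $\|P(Yw)\|_F\le C(\epsilon+\sqrt{A/n})\|Y\|_F$. The other term of $E$ is bilinear in $\xi,\eta$ and has norm at most $6|\xi||\eta|$. So the last equation of (4.5.1) is solved by contraction in the ball $\|Y\|_F\le2\|Pw\|_F$. The bounds on $\xi,\eta,B$ follow.

Summing the entries of $B$ gives $n(\sum\xi_j+\sum\eta_l)=-\sum w+O(\|Pw\|_F^2)$. Finally, $\varphi(1+B)=1+O(A/n)$ by Lemma 4.4. ∎

## 5. Computing the main part of the integral

From now on $A$ is a large absolute constant. Let $\mathcal M\subset\mathbb T$ consist of the matrices that have a scaling in $\mathbb T\cap(1+\Omega)$. This section is devoted to the integral over $\mathcal M$.

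**(5.1) Theorem.**

1. *Let $\Psi$ be a rational function, invariant under scaling, that is holomorphic and bounded by $1$ on $1+\Omega$. Then*
$$\Big|\int_{\mathcal M}\Psi\varphi^Nz^{-n}\,dz\Big|\le Cp_0e^{-n/2}.$$
2. *We have*
$$\int_{\mathcal M}\varphi^Nz^{-n}\,dz=p_0\exp\Big\{-\frac n2+\frac34-\frac1{12n}+o\Big(\frac1n\Big)\Big\}.$$

**(5.2) Passing to independent entries.** Replace each entry of $z$ by a constant $N\times N$ block, and let $\Phi(z)$ be the permanent of the result divided by $(nN)!$. Then
$$\Phi(z)=\frac{(N!)^{2n}}{(nN)!}\sum_T\prod_{j,l}\frac{z_{jl}^{T_{jl}}}{T_{jl}!},$$
where $T$ runs over the non-negative integer matrices with all line sums $N$. The function $G=\varphi^N/\Phi$ is invariant under scaling. By Lemmas 4.4 and 4.5, it is holomorphic and bounded by $e^{CAn}$ on $1+\Omega$.

On the unit circle consider the complex measure of total mass 1
$$d\mu=\frac{n!}{n^n}e^{nz}z^{-n}\frac{dz}{2\pi iz}.$$
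The average of the density of $\mu^{\otimes N}$ over the scalings within $\mathbb T$ is $\Phi z^{-n}/p_0$. Therefore
$$\int_{\mathcal M}\Psi\varphi^Nz^{-n}\,dz=p_0\int_{\mathcal M}\Psi G\,d\mu^{\otimes N}.\tag{5.2.1}$$

**(5.3) Moving the contour.** The measure $\mu^{\otimes N}$ oscillates too much for Part (1). For $0\le t\le1$, let $\mu_t$ be given by the same differential form on the contour
$$z=e^{i\theta+t\psi(\theta)},\qquad\psi(\theta)=\frac{1-\cos\theta}3+\frac1{3n},\qquad|\theta|\le\pi.$$
With $y=1-\cos\theta$, we have $\operatorname{Re}(z-\ln z)\le1-y+\frac29y^2+O(n^{-2})$. So $\mu_t$ has total variation $1+O(1/n)$. Its density in $\theta$ has even modulus, at most $C\sqrt ne^{-cn\theta^2}$.

For $t=1$ the argument of the density is
$$n(e^\psi\sin\theta-\theta)-\arctan\psi'=O\big(n|\theta|^5+|\theta|^3+|\theta|/n\big).\tag{5.3.1}$$
Put $w=z-1$, $\kappa=\int e^{w^2/2}d\mu$ and $\mu'=\kappa^{-1}e^{w^2/2}\mu_1$. Here $\kappa=1+O(1/n)$ is real. The argument of the density of $\mu'$ also obeys the bound (5.3.1). As $\mu'$ has mass 1, its total variation is $1+O(n^{-3})$.

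Integration by parts shows that the moments $m_d=\int w^dd\mu$ satisfy $nm_{d+1}=-d(m_d+m_{d-1})$. Thus $m_1=0$, $m_2=-1/n$, $m_3=2/n^2$, $m_4=3/n^2-6/n^3$ and $m_6=-15/n^3+O(n^{-4})$. Hence
$$N\ln\kappa=-\frac n2+\frac14-\frac{11}{12n}+O(n^{-2}).\tag{5.3.2}$$
The first four moments of $w$ under $\mu'$ are, up to $O(n^{-3})$,
$$n^{-2},\qquad-n^{-1}+n^{-2},\qquad2n^{-2},\qquad3n^{-2}.\tag{5.3.3}$$

Let $u=(e^{i\theta_{jl}}-1)$. Choose a cutoff $0\le\chi(\theta)\le1$ with a bounded Lipschitz constant such that

- $\chi=1$ if $\|u\|_{op}\le R$ and $\|u\|_F^2\le An/100$;
- $\chi=0$ if $\|u\|_{op}\ge2R$ or $\|u\|_F^2\ge An/50$.

On every contour $|w_{jl}-u_{jl}|\le|u_{jl}|^2/3+1/n$. So on the support of $\chi$ we have $\|w\|_{op}\le CR^2$ and $w\in\Omega$.

By the standard bounds for matrices with independent subgaussian entries [Ve18], the set $\{\chi\ne1\}$ has $|\mu_t|^{\otimes N}$-measure at most $e^{Cn}(e^{-cR^2n}+e^{-cN})$. We fix $R$ so large that the integral of $|G|$ over this set, within $\mathcal M$ or within the support of $\chi$, is at most $e^{-2n}$.

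For holomorphic $F$ and $\zeta_\alpha=\theta_\alpha-it\psi(\theta_\alpha)$, where $\alpha$ runs over the entries, we have
$$\frac\partial{\partial t}\Big(F(\zeta)\prod_\alpha\zeta_\alpha'\Big)=\sum_\alpha\frac\partial{\partial\theta_\alpha}\Big(-i\psi(\theta_\alpha)F(\zeta)\prod_{\beta\ne\alpha}\zeta'_\beta\Big).$$
Integrating by parts against $\chi$ leaves only terms supported where $\nabla\chi\ne0$. With $q_0=\sum w^2$ we obtain
$$\int_{\mathcal M}\Psi G\,d\mu^{\otimes N}=\kappa^N\int\chi\Psi Ge^{-q_0/2}\,d\mu'^{\otimes N}+O(e^{-n}).\tag{5.3.4}$$

**(5.4) Proof of Part (1).** Put $U=Pw$ and $q=\sum B^2$. Since $B=(w-U)+(E-PE)$,
$$q=q_0-\sum U^2+2\sum(w-U)E+\sum(E-PE)^2.\tag{5.4.1}$$
On the support of $\chi$ we have $\|U\|_F=O(1)$ and $\|E\|_F=O(n^{-1/2})$, so $q=q_0+O(1)$. In Lemma 4.4,
$$t_2=\frac q{2(n)_2},\qquad t_3=\frac{2\sum B^3}{3(n)_3}=O(n^{-2}),\qquad\sum_{d\ge4}|t_d|=O(n^{-2}),$$
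while $\Phi(1+B)=1+q/(2N)+O(n^{-3/2})$. Hence $\ln G=q_0/2+O(1)$. Part (1) follows from (5.2.1), (5.3.2) and (5.3.4). ∎

**(5.5) Proof of Part (2).** Let $\tilde O$ hide powers of $\ln n$, and let $\simeq$ denote equality up to $\tilde O(n^{-3/2})$. Let $r,r'$ be the vectors of row and column means of $w$.

*Typical matrices.* Under the normalized measure $|\mu'|^{\otimes N}$, the entries of $\sqrt n\,w$ are independent and subgaussian. By (5.3.1), the $d$-th moment of an entry of $w$ differs from (5.3.3) by $O(n^{-(d+3)/2})$. Outside an event of probability $n^{-10}$, we therefore have $\chi=1$ and
$$\begin{gathered}
w_{jl}=\tilde O(n^{-1/2}),\qquad U_{jl}=\tilde O(n^{-1}),\qquad\|w^2+1/n\|_{op}=\tilde O(n^{-1/2}),\\
\textstyle\sum w=\tilde O(n^{1/2}),\qquad q_0=-n+\tilde O(1),\qquad\sum w^3=2+\tilde O(n^{-1/2}),\\
\textstyle\sum U^2=-2+\tilde O(n^{-1/2}),\qquad\operatorname{tr}(w^Tww^Tw)=2n+\tilde O(n^{1/2}),\\
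\textstyle\sum U(w^2+1/n)=\tilde O(n^{-1}),\qquad\sum U^2w\simeq0,\qquad r^Twr'\simeq0.
\end{gathered}$$
The operator norm is bounded by the usual net argument. Each of the other statements says that a polynomial of degree at most 4 in the entries stays within $\tilde O(1)$ standard deviations of its mean. By Section 5.4 the exceptional event is negligible, and we work outside it.

From (4.5.1) we get $\|PE\|_F=\|Y+U\|_F=\tilde O(1/n)$ and $\|E+Uw\|_F=\tilde O(1/n)$. If $\sigma$ is the mean of $w$, then $\xi$ and $\eta$ lie within $\tilde O(n^{-3/2})$ of $\sigma/2-r$ and $\sigma/2-r'$ in Euclidean norm.

*The logarithm of $G$.* The indicator that $d$ indices are distinct is the signed count of the permutations that preserve them. Hence
$$d!\,(n)_d\,t_d=\sum_{\tau,\tau'\in\mathfrak S_d}\operatorname{sgn}(\tau\tau')\sum_{j\circ\tau=j,\ l\circ\tau'=l}\ \prod_{i=1}^dB_{j_il_i}.$$
Only permutations without fixed points contribute. This gives the values of $t_2,t_3$ used above, and
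$$(n)_4\,t_4=\frac{q^2}8+\frac14\operatorname{tr}(B^TBB^TB)-\frac34\sum_j\Big(\sum_lB_{jl}^2\Big)^2-\frac34\sum_l\Big(\sum_jB_{jl}^2\Big)^2+\frac32\sum B^4.$$
Counting free indices and using $\|B\|_{op}=O(1)$, we also get $t_5=\tilde O(n^{-7/2})$ and $t_6=t_2^3/6+\tilde O(n^{-4})$. Replacing $B$ by $w$ changes $\sum B^3$ by $\tilde O(n^{-1/2})$ and the last four terms above by $\tilde O(n^{1/2})$. Therefore
$$Nt_3\simeq\frac4{3n},\qquad N\Big(t_4-\frac{t_2^2}2\Big)\simeq\frac1{2n}+\frac1{2n}-\frac3{2n},\qquad\ln\Phi(1+B)\simeq-\frac1{2n},$$
and so
$$\ln G\simeq\frac q2+\frac q{2(n-1)}+\frac4{3n}.\tag{5.5.1}$$

*The value of $q$.* In (5.4.1) we have $\sum UE\simeq-\sum U^2w\simeq0$. Since $\sum E=-\sum U^2+\tilde O(1/n)$,
$$\sum wE\simeq\sum Yw^2=-\sum Uw^2-\sum(PE)w^2\simeq-\sum Uw^2+\frac2n.$$
Since $U^2$ has rank at most 3,
$$\sum(E-PE)^2\simeq\sum U^2w^2\simeq-\frac1n\sum U^2\simeq\frac2n.$$
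Thus $q\simeq q_0-\sum U^2-2\sum Uw^2+6/n$. By (5.5.1), $\ln G\simeq q_0/2+1/2+\Xi$, where
$$\Xi=-\frac12\sum U^2-\sum Uw^2+\frac{q_0+2}{2(n-1)}-\frac12+\frac{13}{3n}=\tilde O(n^{-1/2}).$$

*Integration.* By (5.3.3) and $\operatorname{tr}P=2n-1$, the integrals of $\sum U^2$, $\sum Uw^2$ and $q_0$ against $\mu'^{\otimes N}$ are
$$-2+\frac3n+O(n^{-2}),\qquad\frac3n+O(n^{-2}),\qquad-n+1+O(n^{-1}).$$
So $\Xi$ has integral $\simeq5/(6n)$.

Next, $\Xi=-\frac12(\sum U^2+2)+\frac1n\sum w+\tilde O(1/n)$. The squares of these two terms have integrals $\simeq1/n$ and $\simeq-1/n$, and their product has integral $\simeq0$. So $\Xi^2$ has integral $\simeq0$. Consequently
$$\int\chi Ge^{-q_0/2}\,d\mu'^{\otimes N}\simeq\exp\Big\{\frac12+\frac5{6n}\Big\}.$$
Together with (5.2.1), (5.3.2) and (5.3.4), this proves Part (2). ∎

## 6. Correlations in a band

Let $M=(S_1,\dots,S_n)$ be a sequence of sets of symbols. Put $D_s=\{j:s\in S_j\}$ and $\omega(M)=\prod_s\omega_{|D_s|}$. We say that $M$ has a *leaf* if $|D_s|=1$ for some $s$. The next theorem contains all that we need to know about bands.

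**(6.1) Theorem.**

1. *We have $p=p_0\exp\{-n/2+3/4-1/(12n)+o(1/n)\}$.*
2. *Let $k_1,\dots,k_n\ge0$ have sum $K$. There are forms $T_M$ on $V^{\otimes S_1},\dots,V^{\otimes S_n}$, indexed by the sequences with $|S_j|=k_j$, such that*
$$\mathbf E_\nu\prod_j\sum_{|S|=k_j}f_{j,S}(a_j)=\sum_MT_M(f_{1,S_1},\dots,f_{n,S_n})$$
*for all harmonic families $(f_{j,S})_S$. They satisfy $\|T_M\|_*\le C^K\omega(M)$. If $M$ has a leaf, then $\|T_M\|_*\le C^Ke^{-cN}\omega(M)$.*

Given $z$, choose any functionals $\ell_j$ with $\ell_j(1)=1$. Let $\Lambda_{z,D}$ be the form $\Lambda_z$ with $j$-th argument $g_j-\ell_j(g_j)$ for $j\in D$ and $1$ for $j\notin D$. With $f_j=\sum_Sf_{j,S}$, Lemma 3.2 gives
$$\Lambda_z^{\otimes N}(f_1,\dots,f_n)=\sum_M\Big(\bigotimes_s\Lambda_{z,D_s}\Big)(f_{1,S_1},\dots,f_{n,S_n}).\tag{6.1.1}$$
We obtain $T_M$ by inserting this into (2.2.2), with functionals that depend on $z$.

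**(6.2) Lemma.** *For $z\in1+\Omega$, let $\ell_j(g)=\Lambda_z(1,\dots,g,\dots,1)/\varphi(z)$, with $g$ in position $j$. Then $\Lambda_{z,D}/\varphi(z)$ is holomorphic and invariant under scaling, it vanishes if $|D|=1$, and its norm $\|\cdot\|_*$ is at most $C^{|D|}\omega_{|D|}$.*

*Proof.* Only the bound needs an argument, and it is trivial for empty $D$. Divide each row by its mean, so that $z_j=1+h_j$ with $h_j$ of mean zero. Then $\sum\|h_j\|\le C\sqrt n$, and $|\varphi(z)|\ge c$ by Lemma 4.5.

Consider $\Lambda$ with $d$ free arguments of mean zero and the others equal to $z_j$. Expanding in the $h_j$ and using (4.3.1), we bound its norm by
$$\sum_mC^{d+m}\omega_{d+m}\frac{(C\sqrt n)^m}{m!}\le C^{d+1}\omega_d.$$
Put $g'=z_jg-(\mathbf Ez_jg)z_j$, which has mean zero and norm at most $C\|g\|$. Then $z_j(g-\ell_j(g))=g'-\beta z_j$, where $|\beta|\le Cn^{-1/2}\|g\|$ by the case $d=1$. Expanding each free argument in this way proves the lemma. ∎

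**(6.3) Reduced matrices.** Call $z=1+w\in\mathbb T$ *reduced* if it minimizes $\|w\|_F$ among its scalings in $\mathbb T$. Its row and column means $1+r_j$ and $1+r'_l$ then lie in $[0,1]$. Put
$$\delta=\frac{\|w\|_F^2}n=\sum_j\|z_j-1\|^2=-2\sum_jr_j=-2\sum_lr'_l.$$
We extend $\delta$ to $\mathbb T$ by invariance. Comparing $z$ with the scalings in which one row equals 1, we get
$$\sum_{j,j'}\big(1-|\langle z_j,z_{j'}\rangle|^2\big)\ge\frac{n\delta}2.\tag{6.3.1}$$

Fix a small absolute constant $c_0>0$. If $\delta>c_0n$, put $z'=z$ and let every $\ell_j$ be the mean.

If $\delta\le c_0n$, form $z'$ by adding to each row of mean less than $1/10$ an independent constant, uniform on the circle of radius $1/5$. We call these rows *modified*. There are at most $\delta$ of them. Since $\Lambda_z^{\otimes N}$ is a polynomial in $z$, it is the average of $\Lambda_{z'}^{\otimes N}$. All rows of $z'$ have means of modulus at least $1/10$. We take $\ell_j(g)=\mathbf Ez'_jg/\mathbf Ez_j'$, so that $z'_j(g-\ell_j(g))$ has mean zero and norm at most $C\|g\|$.

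**(6.4) Lemma.** *For $|D|=d$ we have $\|\Lambda_{z',D}\|_*\le C^{d+1}\omega_de^{-c\delta}$, with constants that do not depend on $A$.*

*Proof.* We apply Lemma 4.3. If $d>c_0n$, blocks of the first kind suffice, since $\delta\le2n$. So let $d\le c_0n$, and let $b$ be the number of modified rows outside $D$.

Choose $\lfloor n/4\rfloor$ disjoint pairs at random among the unmodified rows outside $D$. By (6.3.1), for some choice the sum of $1-|\langle z_j,z_{j'}\rangle|^2$ over the pairs is at least $(\delta-4d-4b)/10$. The product of their costs is at most $\exp\{-c\max(0,\delta-4d-4b)\}$.

If $\delta>c_0n$, then $b=0$ and we leave all other rows single. The claim follows because $e^{-c'n}\le C^d\omega_d$ for each $c'>0$ and a suitable $C$.

If $\delta\le c_0n$, at least $n/3$ unused, unmodified rows outside $D$ satisfy $\|z_j-1\|^2\le10\delta/n$. Pair each of the $b$ modified rows with one of them. A modified row has squared norm at most $1.08$, and its scalar product with its partner has modulus at most $0.4$. So the squared cost is less than $2/3$. Give each row of $D$ another $\lfloor n/(4d)\rfloor$ such partners. The product of all costs is at most
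$$C^d\Big(\frac{d+\delta}n\Big)^{d/2}e^{-c\delta}\le C^d\omega_de^{-c\delta/2}.\qquad∎$$

**(6.5) Lemma.** *Uniformly for $\delta<A$, we have $|\varphi(z')|\le e^{-\delta/2}+o(1)$.*

*Proof.* Fix a small $\epsilon'>0$, and call a row or column exceptional if $|r_j|$ or $|r_l'|$ exceeds $\epsilon'$. There are at most $A/\epsilon'$ exceptional lines, and they include the modified rows. With probability $1-o(1)$, the permutation $\pi$ uses no entry lying in two of them.

Condition on the entries that $\pi$ uses in the exceptional lines. Lemma 4.5, applied with $2A$, shows that the normalized permanent of the remaining minor is
$$\exp\Big\{-\frac\delta2-\sum r_j-\sum r_l'+O(A\epsilon')+o(1)\Big\},$$
where the sums run over the exceptional lines. The product of the conditioned entries has modulus at most $(6/5)^A$. Its expectation is the product of the means of these lines, up to $o(1)$.

An unmodified row has mean $1+r_j\le e^{r_j}$, and similarly for columns, up to $o(1)$. A modified row has mean of modulus at most $0.3<e^{r_j}$. Now let $\epsilon'\to0$. ∎

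**(6.6) Proof of Theorem 6.1.** Outside $\mathcal M$ we replace $z$ by a reduced scaling and average (6.1.1) over $z'$. We claim that
$$\int_{\mathbb T\setminus\mathcal M}\sup_{z'}\prod_s\|\Lambda_{z',D_s}\|_*\,dz\le C^K\omega(M)e^{-cN}p_0.\tag{6.6.1}$$

A proportion $e^{-O(n\ln n)}$ of the scalings of any matrix lie entrywise within $n^{-4}$ of a reduced one. So for an invariant set $\mathcal N$ and fixed $\beta>0$,
$$\int_{\mathcal N}e^{-\beta N\delta/2}dz\le e^{O(n\ln n)}\int_{\mathcal N'}e^{-\beta n\|z-1\|_F^2/2}dz,\tag{6.6.2}$$
where $\mathcal N'$ is the entrywise $n^{-4}$-neighborhood of the reduced matrices in $\mathcal N$. Over all of $\mathbb T$, the last integral equals $\beta^{-N/2}p_0e^{O(n\ln n)}$.

By Lemma 6.4 and (6.6.2), the region $\delta\ge A$ contributes at most $C^{N+K}\omega(M)e^{-cAN}p_0$. This is small enough once $A$ is large.

In the region $\delta<A$, use Lemma 6.4 for the at most $K$ symbols with $D_s\ne\emptyset$ and Lemma 6.5 for the others. The integrand is at most $C^K\omega(M)e^{-N\delta/2+o(N)}$. A reduced matrix in this region and outside $\mathcal M$ has $\|Pw\|_F\ge\epsilon\sqrt n$. Hence some $|r_j|$ or $|r'_l|$ is at least $\epsilon^2/A$, and the sum of $|w|^2$ along that line is at least $cn$. Such matrices carry a proportion at most $e^{-cN}$ of the product density $e^{-n\|z-1\|_F^2/2}$. So (6.6.2) with $\beta=1$ completes the proof of (6.6.1).

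The case $K=0$ of (6.6.1) and Theorem 5.1(2) give Part (1).

Part (2) is trivial for $K=0$, so let $K\ge1$. On $\mathcal M$ we use the functionals of Lemma 6.2. The integrand for $M$ is $\varphi^Nz^{-n}\bigotimes_s(\Lambda_{z,D_s}/\varphi)$, which vanishes if $M$ has a leaf. Apply Theorem 5.1(1) to each linear functional of this tensor product. It shows that the integral has norm at most $C^K\omega(M)p_0e^{-n/2}$. Adding (6.6.1) and dividing by $p$ proves Part (2). ∎

## 7. The terms of low level

The bound below holds for all $\mathbf k$, and is useful when $K/N^2$ is small.

**(7.1) Theorem.** *For every $\mathbf k\ne\mathbf 0$ we have $|Z_{\mathbf k}|\le(CK/N^2)^{K/4}$.*

We encode the weights $\omega$ as moments. Let $x$ be a large constant times the product of two independent variables: the modulus of a standard Gaussian, and a variable equal to $2$ or $-1$ with probabilities $1/3$ and $2/3$. Then $x$ is subgaussian, $\mathbf Ex=0$ and $\mathbf Ex^d\ge d^{d/2}$ for $d\ge2$.

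Let $\mathcal L$ be a set of bands and stacks. Attach independent variables $x_I,x'_J$ to the bands and stacks, distributed as $x+1$ on $\mathcal L$ and as $x$ elsewhere. For non-negative arrays $y,u,u'$, put
$$F=\mathbf E\prod_{e=(I,J)}\big(1+y_ex_Ix'_J+u_ex_I+u'_ex'_J\big),\qquad\alpha_I=\sum_Ju_{IJ},\qquad\alpha'_J=\sum_Iu'_{IJ}.$$

**(7.2) Lemma.** *For every $c_1>0$ there are $0<\epsilon_1<1$ and $C_1$ with the following property. If $|\alpha|^2=|\alpha'|^2=\tau$ and $\|y\|_F=\epsilon_1\min(1,\tau^{1/4})$, then $\ln F\le c_1|\mathcal L|+C_1\tau$.*

*Proof.* All moments are non-negative, so $F\le\mathbf E\exp\{x^Tyx'+\alpha^Tx+\alpha'^Tx'\}$. For centered subgaussian variables and small $\|y\|_F$, this expectation is at most $\exp\{C(\|y\|_F^2+|\alpha|^2+|\alpha'|^2)\}$. This follows from the Cauchy–Schwarz inequality and the bound for decoupled chaos in [Ve18, Section 6.2]. Separating the means of the variables in $\mathcal L$, we get
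$$\ln F\le C\big(\|y\|_F^2+\tau+|\mathcal L|\,\|y\|_F+\sqrt{|\mathcal L|\tau}\big).$$
This proves the lemma unless $\mathcal L=\emptyset$ and $\tau<1$.

In that case $F$ is a polynomial in $y,u,u'$ with non-negative coefficients. Give $y$ weight 1 and $u,u'$ weight 2. In a monomial of weight 1, 2 or 3 some $x_I$ or $x'_J$ occurs exactly once, so its coefficient vanishes. Hence
$$F-1\le\tau F(\tau^{-1/4}y,\tau^{-1/2}u,\tau^{-1/2}u')\le C\tau.\qquad∎$$

**(7.3) Proof of Theorem 7.1.** Expand each box by Theorem 3.1. Apply Theorem 6.1 first in every band and then in every stack, and use Lemma 4.2. This gives
$$|Z_{\mathbf k}|\le C^K\prod_e\Big(\frac{k_e}N\Big)^{k_e/4}\sum_{\mathcal L}e^{-cN|\mathcal L|}\,\Sigma_{\mathcal L},\tag{7.3.1}$$
where
$$\Sigma_{\mathcal L}=\sum\ \prod_e\Big(\frac{k_e}N\Big)^{j_e}\prod_I\omega(M_I)\prod_J\omega(M'_J).$$
The last sum runs over the choices of $k_e$-sets $S_e,S'_e$ for which $\mathcal L$ is the set of bands and stacks with a leaf. Here $M_I=(S_{IJ})_J$, $M'_J=(S'_{IJ})_I$ and $j_e=|S_e\setminus S'_e|$. Boxes with $k_e=0$ are omitted throughout.

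Let $K_I$ and $K'_J$ be the row and column sums of $\mathbf k$. Apply Lemma 7.2 with $c_1=c/2$, $\tau=K/N$ and
$$y_e=\frac{\sqrt{\beta k_e}}n,\qquad u_e=\frac{k_e}{\sqrt{NK_I}},\qquad u'_e=\frac{k_e}{\sqrt{NK'_J}},\qquad\beta=\epsilon_1^2\min(\tau^{-1},\tau^{-1/2}).$$
Expand $F^N$, with one factor $F$ for each symbol. All terms are non-negative. The term corresponding to a choice of sets counted in $\Sigma_{\mathcal L}$ is at least
$$\prod_e(ny_e)^{k_e-j_e}(nu_eu'_e)^{j_e}\prod_I\omega(M_I)\prod_J\omega(M_J').$$
Consequently,
$$\Sigma_{\mathcal L}\le F^N\prod_ek_e^{-k_e/2}\Big(\frac1\beta+\frac{K_IK'_J}{Nk_e}\Big)^{k_e/2}\le F^N\Big(\frac1\beta+\frac KN\Big)^{K/2}\prod_ek_e^{-k_e/2}.$$
The second step is the arithmetic-geometric mean inequality with weights $k_e/K$.

We have $K/N\le1/\beta$ and $F^N\le C^Ke^{cN|\mathcal L|/2}$. Summing over $\mathcal L$ in (7.3.1), we get
$$|Z_{\mathbf k}|\le C^KN^{-K/4}\beta^{-K/2}\prod_ek_e^{-k_e/4}.$$
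There are $N$ boxes, so $\prod k_e^{-k_e}\le\min(1,N/K)^K$. The theorem follows, both for $K\le N$ and for $K>N$. ∎

## 8. The terms of high level

For $K$ of order $N^2$ we can afford to lose a factor $e^{o(N^2)}$, but not a factor $C^K$.

**(8.1) Theorem.** *Uniformly in $\mathbf k$, we have $|Z_{\mathbf k}|\le2^{-K/4}e^{o(N^2)}$.*

Only partitions with at most $n$ rows occur in $L^2(X)$. Let $r=\lfloor\sqrt n\rfloor$, and let $t(\lambda)$ be the number of cells of $\lambda$ below row $r$.

**(8.2) Lemma.** *If $\lambda$ has level $k$, then $\|\Gamma\Pi_\lambda\|_{op}\le e^{o(N)}2^{-k/4}r^{-t(\lambda)/12}$.*

*Proof.* Since $\|\Gamma\Pi_\lambda\|_{op}^4\dim\lambda\le\operatorname{tr}\Gamma^4$, it suffices to show that
$$\operatorname{tr}\Gamma^4\le e^{o(N)}\qquad\text{and}\qquad\dim\lambda\ge e^{-o(N)}2^kr^{t/3},\quad\text{where }t=t(\lambda).$$

The kernel $\Gamma^2(b,b')$ equals $N!/(n!)^{3n}$ times the number of maps $a$ that fill a box with both $b$ and $b'$. Let $T_{jl}=\#\{s:b(s)=j,\ b'(s)=l\}$ and $m_{jl}=\sum_{j'\ge j}T_{j'l}$. Choose $a$ on the classes $b^{-1}(j)$ in turn. A symbol counted by $T_{jl}$ has $m_{jl}$ admissible values.

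Brègman's theorem [Br73] bounds the permanent of a 0-1 matrix with row sums $m_i$ by $\prod(m_i!)^{1/m_i}$. So the number of maps $a$ is at most $\prod(m_{jl}!)^{T_{jl}/m_{jl}}$. By Stirling's formula and $m^T\le(m)_Te^{T^2/m}$,
$$\Gamma^2(b,b')\le\exp\Big\{O(n\ln^2n)+\sum\frac{T_{jl}^2}{m_{jl}}\Big\}\le\exp\Big\{O(n^{3/2}\ln n)+\sum_{T_{jl}>\sqrt n}T_{jl}\Big\}.$$
For independent $b,b'$, the $T_{jl}$ are independent Poisson variables of mean 1 conditioned on their line sums, an event of probability $e^{-O(n\ln n)}$. Hence
$$\operatorname{tr}\Gamma^4=\mathbf E\,\Gamma^2(b,b')^2\le e^{o(N)}\Big(1+\sum_{m>\sqrt n}\frac{e^{2m}}{m!}\Big)^N=e^{o(N)}.$$

The hook formula gives
$$\dim\lambda\ge\frac{N!}{\prod\lambda_i!}\prod_i\binom{\lambda_i+n-1}{\lambda_i}^{-1}.$$
Since $\lambda_i\le N/i$, the multinomial coefficient is at least $e^{-o(N)}2^{k-t}r^t$. The binomial coefficients are at most $(N+1)^n$ for $i\le r$, and at most $r^{\lambda_i/2}(1-r^{-1/2})^{-n}$ for $i>r$. Thus $\dim\lambda\ge e^{-o(N)}2^{k-t}r^{t/2}$, which is enough. ∎

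Let $v\in V^{\otimes n}$ be the density of a random permutation, so that $\|v\|^2=n^n/n!\le e^n$.

**(8.3) Lemma.** *Let $0\le H_j\le1$ be operators on $V$ with $\operatorname{tr}H_j\le\alpha n$, where $\alpha=\alpha(n)\to0$. Then $\langle v,(H_1\otimes\dots\otimes H_n)v\rangle\le e^{o(n)}$.*

*Proof.* For $H\ge0$, let $\gamma$ be a complex Gaussian vector with covariance matrix $H$. Then
$$\langle v,H^{\otimes n}v\rangle=\frac{n^n}{n!}\operatorname{per}H=\frac{n^n}{n!}\mathbf E\prod_l|\gamma_l|^2\le\frac{\mathbf E|\gamma|^{2n}}{n!}=h_n(H),\tag{8.3.1}$$
where $h_n(H)$ is the complete symmetric polynomial of degree $n$ in the eigenvalues.

Let $\bar H$ be the average of the $H_j$, and let $W$ be spanned by its eigenvectors with eigenvalues at least $\sqrt\alpha$. Then $\dim W\le\sqrt\alpha\,n$. Write $v=\sum v_m$, where $v_m$ has exactly $m$ tensor factors in $W^\perp$. By the triangle inequality it suffices to prove the bound for each $v_m$. Put $x=4/\ln(1/\alpha)$.

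Suppose that $m\ge xn$. Since $v_m$ is symmetric,
$$\Big\langle v_m,\bigotimes_jH_j\,v_m\Big\rangle\le\frac{n^n}{n!}\langle v_m,\bar H^{\otimes n}v_m\rangle\le e^{2n}\alpha^{m/2}\le1.$$
If $m<xn$, apply (8.3.1) to the operator equal to $1$ on $W$ and to $x$ on $W^\perp$. This gives
$$\|v_m\|^2\le x^{-xn}\binom{n+\dim W}n(1-x)^{-n}=e^{o(n)}.\qquad∎$$

**(8.4) Proof of Theorem 8.1.** Let $g$ be the density of $\nu$ on $X^n$, and let $\Pi=\Pi_{\lambda^1}\otimes\dots\otimes\Pi_{\lambda^n}$. Restriction to $X$ commutes with $\mathfrak S_N$. So the description of $\nu$ in Section 2.2 gives $\|\Pi g\|\le p^{-1}\|\Pi v^{\otimes N}\|$, and $p^{-1}=e^{o(nN)}$.

Let $H$ have $r$ eigenvalues equal to $1$ and $n-r$ eigenvalues equal to $r^{-1/12}$. By Schur–Weyl duality, the average of $H^{\otimes N}$ over the unitary conjugates of $H$ is
$$\sum_\lambda\frac{s_\lambda(H)}{s_\lambda(1^n)}\Pi_\lambda,$$
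where $s_\lambda$ is the Schur polynomial. Let $\lambda^-$ be $\lambda$ without its first $r$ rows. The tableaux whose $i$-th row is filled with $i$ for all $i\le r$ give $s_\lambda(H)\ge r^{-t(\lambda)/12}s_{\lambda^-}(1^{n-r})$. Weyl's dimension formula gives $s_\lambda(1^n)\le(N+1)^{rn}s_{\lambda^-}(1^{n-r})$.

Apply Lemma 8.3 to independent conjugates of $H$, once for each of the $N$ symbols. We obtain
$$\|\Pi g\|\le e^{o(nN)}\prod_jr^{t(\lambda^j)/24}.\tag{8.4.1}$$

Now split each $\Gamma_{k_e}$ into isotypic parts $\Gamma\Pi_{\lambda^e}$. This writes $Z_{\mathbf k}$ as a sum of at most $(N+1)^{nN}=e^{o(N^2)}$ terms. Each term is a matrix element of $\bigotimes_e\Gamma\Pi_{\lambda^e}$ between the tensor product of the projected densities of the bands and that of the stacks. Every box lies in one band and one stack, so the powers of $r$ in Lemma 8.2 and (8.4.1) cancel. What remains is $2^{-K/4}e^{o(N^2)}$. ∎

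## 9. Proofs of the main theorems

**(9.1) Proof of Theorem 1.3.** By (2.1.1), we must show that $\sum_{\mathbf k\ne\mathbf 0}Z_{\mathbf k}=O(n^{-4})$.

By Theorem 3.1, $Z_{\mathbf k}=0$ if some $k_e=1$. It also vanishes if a row or column of $\mathbf k$ has exactly one non-zero entry. Indeed, each coordinate of $\nu$ is uniform on $X$, and for $k>0$ the kernel $\Gamma_k$ has mean zero in each variable. So we may assume that $K\ge8$ and that $\mathbf k$ has at most $K/4$ non-zero rows and at most $K/4$ non-zero columns.

There are at most $n^{K/2}K^{2K}$ such arrays with sum $K$. By Theorem 7.1, those with $K\le\ln^2n$ contribute at most
$$\sum_{8\le K\le\ln^2n}\big(CK^{9/4}n^{-1/2}\big)^K=O(n^{-4}).$$

In general, an array with sum $K$ and no entry 1 has at most $K/2$ non-zero entries. So there are at most $C^K(1+N/K)^{K/2}$ of them. By Theorem 7.1 they contribute at most
$$\Big(\frac CK+\frac{CK}{N^2}\Big)^{K/4}.$$
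This is at most $2^{-K}$ for $\ln^2n<K\le c_2N^2$, where $c_2>0$ is a small absolute constant.

Finally, there are at most $N^N=e^{o(N^2)}$ arrays in all. By Theorem 8.1, those with $K>c_2N^2$ contribute at most $e^{-cN^2}$. ∎

**(9.2) Proofs of Theorems 1.4 and 1.1.** Theorem 1.4 follows from (2.2.1) and Theorem 6.1(1). Substituting it into Theorem 1.3 gives Theorem 1.1. ∎
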